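# Isospectral sets on the line with discrete spectrum are path connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gesztesy and Simon asked whether the set of all potentials on ℝ with the spectrum of the harmonic oscillator is connected. We prove that it is path connected in $L^p_{loc}$, in $C^m$ and in $C^\infty$. The same holds for every discrete spectrum that is bounded below. No condition at infinity is imposed on the potentials.

## 1. The problem and the result

For real $V\in L^1_{loc}(\mathbb R)$ let $H_V=-d^2/dx^2+V$. If $H_V$ is bounded below, it has a unique self-adjoint realization. Gesztesy and Simon [GS] asked whether
$$\{V:\ \operatorname{spec}H_V=\{1,3,5,\dots\}\}$$
is connected, and posed the same question in $C^m$ and $C^\infty$. They also asked whether $\log(|x|+1)+e^x$ can be joined isospectrally to its reflection, and suggested that some isospectral sets might have two components.

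The best previous results that I know are these.

- McKean–Trubowitz [MT] and Levitan [L] treated rapidly decaying perturbations of $x^2$.
- The work of Chelkak, Kargaev and Korotyaev [CKK] gives connectedness among potentials $x^2+p$ with $p',xp\in L^2$. Chelkak and Korotyaev [CK] parametrized the corresponding half-line class.
- Gesztesy, Simon and Teschl [GST] showed that finitely many Dirichlet data can be changed at will.
- On the half-line, [GS] proves connectedness in general, using convexity of the set of spectral measures. As explained there, this convexity fails on the line.

**Theorem.** *Let $\mathcal X$ be $L^p_{loc}(\mathbb R)$, $1\le p<\infty$, or $C^m(\mathbb R)$, $0\le m\le\infty$, with the topology of convergence on compact intervals. Let $V_0,V_1\in\mathcal X$ be real. Suppose that $H_{V_0}$ and $H_{V_1}$ are bounded below and have the same purely discrete spectrum. Then $V_0$ and $V_1$ are joined by a continuous path $V_t\in\mathcal X$ of real potentials with this spectrum. Moreover, $V_t\in C^\infty$ for $1/3\le t\le2/3$.*

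This answers all the questions above.

**Method.** The starting point is the scheme of [CK]: encode spectral data in analytic generating functions, split the spectral map into a linear part and a remainder with better decay, and change norming constants by Darboux transformations. We use this scheme to repair a path of spectral data that need not come from potentials in $\mathcal X$.

The linear part can be degenerate: at an even potential, Darboux variations are odd. We remove the degeneracy by first rotating the phases of the eigenfunctions, in the spirit of Coron's return method in control theory.

**Notation.** Put $\langle z\rangle=(1+|z|^2)^{1/2}$, $I_j=[j,j+1)$, $J=\operatorname{diag}(1,-1)$ and $\sigma=1/100$. A measure $\nu$ has Fourier transform $\hat\nu(x)=\int e^{-ikx}d\nu(k)$ and Cauchy transform $\int(k-z)^{-1}d\nu(k)$. A function is *symmetric* if $F(-\bar z)=\overline{F(z)}$.

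Fix an even real Gevrey cutoff $\hat\varphi$, equal to 1 on $[-1,1]$ and supported in $[-2,2]$, such that $|\varphi(z)|\le Ce^{2|\operatorname{Im}z|-|z|^{2/3}}$. Put $\varphi_R(z)=R\varphi(Rz)$.

## 2. Spectral data

Subtract the lowest eigenvalue. Write the spectrum as $\{k_n^2\}$ with $0=k_0<k_1<\cdots$, and put $k_{-n}=-k_n$. After a common translation, no eigenfunction of $H_{V_0}$ or $H_{V_1}$ vanishes at $0$.

Let $\mathcal Q=\{q:q'\in\mathcal X\}$, and let $\mathcal Q_+$ be the same space on $[0,\infty)$. The logarithmic derivative $q_i\in\mathcal Q$ of the ground state satisfies $V_i=q_i^2+q_i'$. Consider the Dirac system
$$y'=\begin{pmatrix}iz&q\\ q&-iz\end{pmatrix}y .$$
The square of its self-adjoint operator is $H_{q^2+q'}\oplus H_{q^2-q'}$, acting on $y_1\pm y_2$. For $\operatorname{Im}z>0$, the solutions square integrable at $\pm\infty$ have initial vectors $Y_+=(1,s_+)^T$ and $Y_-=(s_-,1)^T$, where $|s_\pm|<1$.

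For $q\in\mathcal Q$, integration by parts shows that the transfer matrix from $R$ to $0$, multiplied by $e^{izR}$, is $\operatorname{diag}(1,e^{2izR})+O(1/|z|)$. Hence for every $R$,
$$|s_\pm(z)|\le e^{-R\operatorname{Im}z}+C_R/|z|. \tag{1}$$

A **state** is a pair $s_\pm$ of symmetric meromorphic inner functions in $\mathbb C_+$ such that the real solutions of $s_+s_-=1$ are exactly the $k_n$. States carry the topology of locally uniform convergence. The Weyl functions of $q_0$ and $q_1$ are states with $s_\pm(0)=1$. Conversely, if the Weyl functions of $q$ form such a state, then $\operatorname{spec}H_{q^2+q'}=\{k_n^2\}$.

For a state put
$$g=\frac{1+s_+s_-}{1-s_+s_-},\qquad r_\pm=\frac{2s_\pm}{1-s_+s_-},\qquad M=\frac i2\begin{pmatrix}g&r_-\\ r_+&g\end{pmatrix}.$$
Then $g^2=1+r_+r_-$, $s_\pm=r_\pm/(1+g)$ and $MJY_\pm=\pm\frac i2Y_\pm$. The function $M$ is Herglotz, with measure
$$\Sigma=\sum_n\Psi_n\Psi_n^*\,\delta_{k_n},\qquad \Psi_n=(\zeta_n,\bar\zeta_n)^T,$$
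where
$$w_n:=|\zeta_n|^2=\frac1{|s_+'(k_n)|+|s_-'(k_n)|},\qquad Z_n:=\zeta_n/\bar\zeta_n=s_-(k_n).$$
The poles of $M$ are fixed. Thus $w_n$, $Z_n$ and $s_\pm'(k_n)$ depend continuously on the state.

For $F$ analytic and polynomially bounded on $\operatorname{Im}z\ge1$, let
$$\check F(x)=\frac1{2\pi}\int_{\operatorname{Im}z=1}F(z)e^{-izx}dz .$$
This is a distribution supported in $[0,\infty)$. For a pair $F=(F_+,F_-)$ put
$$\rho[F](x)=\check F_+(x)-\check F_-(-x).$$
We use two elementary facts.

**(F1)** If $\check F_1,\check F_2\in\mathcal Q_+$, then a convergent power series in $F_1,F_2$ without constant term also has its transform in $\mathcal Q_+$, with continuous dependence. Indeed, products become Volterra convolutions, whose series converge in $\mathcal Q_+$.

**(F2)** If $\check F_\pm\in C^\ell[0,\infty)$, then the $\ell$-jets of $\rho[F]$ at $0\pm$ agree exactly when $F_-(z)=F_+(-z)$ as formal expansions through order $z^{-\ell-1}$. The expansions are those at $i\infty$, obtained by integrating by parts.

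**Lemma 1.** *If a state comes from $q\in\mathcal Q$, then $\rho[r]\in\mathcal Q$. Conversely, a state with $r_\pm(iy)\to0$ as $y\to\infty$ and $\rho[r]\in\mathcal Q$ comes from a real $q\in\mathcal Q$, which depends continuously on $\rho[r]$.*

*Proof.* Let $H$ be the transform of $-s_+/(1+s_+)$. Then $4H'(2x)$ is Simon's $A$-function of $V=q^2+q'$. By [S, Theorems 1.4, 2.5, 3.1], $A$ depends locally on $V$, the difference $A-V$ is continuous, and $V\in C^m$ implies $A\in C^m$. So $q\in\mathcal Q_+$ implies $H\in\mathcal Q_+$.

For the converse we use Krein's theorem (see [D]). It says that $q\mapsto H$ is a bijection from the real continuous functions on $[0,\infty)$ onto those real continuous $H$ for which the identity plus the operator with kernel $H(|u-v|)$ is strictly positive on every $L^2(0,x)$. The inverse is given by
$$\mathcal K_x(u)+\int_0^xH(|u-v|)\mathcal K_x(v)\,dv=H(u),\qquad q(x)=2\mathcal K_{2x}(2x).$$
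For a state these operators are nonnegative, since $\operatorname{Re}\frac{1-s_+}{1+s_+}\ge0$. They are strictly positive, since the translates of a null vector would give an infinite-dimensional kernel on a longer interval.

If $H\in C^\ell$, rescale the equation to $[0,1]$. Its kernel $xH(x|u-v|)$ is $C^\ell$ in $x$, so $q\in C^\ell$, with continuous dependence on $H$. For $H\in W^{1,p}_{loc}$ the same conclusion follows by setting $u=x$ and differentiating, using $\partial_x\mathcal K_x(u)=-\mathcal K_x(x)\mathcal K_x(x-u)$.

The left half-line is treated by reflection. Fact (F1) lets us pass between the two functions $H$ and $\check r_\pm$. The condition $r_\pm(iy)\to0$ excludes terms of $\check r_\pm$ supported at $0$.

It remains to match the two sides. The expansions of $s_\pm$ are the formal solutions of $s_\pm'=q\mp2izs_\pm-qs_\pm^2$. Their coefficients depend triangularly on the jets of $q$ at $0\pm$. So the jets agree exactly when $s_-(z)=s_+(-z)$ to the corresponding order. This is equivalent to $r_-(z)=r_+(-z)$, and (F2) applies. ∎

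## 3. A rough path

**Proposition 2.** *There is a continuous path of states, equal to the state of $q_0$ for $t\le1/3$ and to that of $q_1$ for $t\ge2/3$, such that for every $R$*
$$|s_\pm(k+iy)|\le e^{-Ry}+C_R\,d_t(k)^{-3/4}\qquad(y\ge1). \tag{2}$$
*Here*
$$d_t(k)=1+\Big(\langle k\rangle^{-1}+\sum_\pm\big(D(t)+\langle k\pm K(t)\rangle\big)^{-1}\Big)^{-1}.$$
*The functions $K,D:[0,1]\to[1,\infty]$ are continuous, constant for $t\le1/3$, and infinite exactly for $t\ge2/3$.*

*Proof.* Put $m_\pm=i(1-s_\pm)/(1+s_\pm)$ and $F=m_++m_-$. For $q_0$ and $q_1$ these are odd Herglotz functions, and $m_+,m_-$ have no common pole. The zeros of $F$ are the $k_n$. Its poles are $\pm\mu_n$ with $\mu_n\in(k_{n-1},k_n)$, and each pair of poles belongs to one *side*, $+$ or $-$.

We replace the data of $q_0$ by those of $q_1$ one index at a time, as in [GST]. At step $N$ we first slide $\mu_N$ and then, if necessary, change its side. Put $K=k_N$ and $\delta(z)=\operatorname{dist}(z,\{\pm K\})$. We claim that throughout step $N$, on each fixed half-plane $\operatorname{Im}z\ge y_*>0$,
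$$|s_\pm(z)|\le Ce^{-R\operatorname{Im}z}+C_R/|z|+o(1)\delta(z)^{-4/5}. \tag{3}$$
Here $C$ is absolute and $o(1)$ refers to $N\to\infty$. For each fixed $N$ the same arguments give (3) with $O(1)$.

*Sliding.* Moving $\mu$ to $\tilde\mu$ in its gap means multiplying $F$ by $(z^2-\mu^2)/(z^2-\tilde\mu^2)$. The result is Herglotz and tends to $2i$ at $i\infty$. Splitting its partial fractions according to sides gives a state.

Let $\nu$ be the difference, between $q_1$ and $q_0$, of the Herglotz measures of one of $m_+$, $m_-$, $\log F$. By Lemma 1 and (F1), $\hat\nu$ is locally of bounded variation. So $|\nu*\varphi_R|\le C_R\langle k\rangle^{-1}$. Also $\nu-\nu*\varphi_R=\Delta'$ with
$$|\Delta(k)|\le C\int\langle R(k-u)\rangle^{-2}\,d|\nu|(u).$$
By (1) at $k+i/R$, we have $\limsup_{|k|\to\infty}|\Delta(k)|\le C/R$.

Let $S$ be whichever of $\{|k|\le K\}$ and $\{|k|>K\}$ does not contain $\operatorname{Re}z$. Integrate $\Delta'$ by parts, and let first $K$ and then $R$ tend to infinity. For every fixed $\delta_0>0$ we get
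$$\int_S\frac{d\nu(k)}{k-z}=o(1)\delta(z)^{-9/10}\qquad(\delta(z)\ge\delta_0). \tag{4}$$

Let the superscript $\iota$ refer to $q_1$ where $|\operatorname{Re}z|\le K$, and to $q_0$ elsewhere. By (1), distant translates of $\Sigma$ tend to $dk/2\pi$ times the identity, so $k_N-k_{N-1}\to0$. The measure of $\log F$ has density between $0$ and $1$. It agrees with that of $\log F^\iota$ outside $k_{N-1}\le|k|\le K$. Thus (4) gives
$$F/F^\iota=1+o(1)\delta^{-9/10}\qquad(\delta\ge\delta_0).$$
This compares the residues of $m_\pm$ and $m_\pm^\iota$ where $\delta\ge\delta_0$. The remaining residues have total mass at most $C\delta_0$ for large $N$, as one sees by evaluating at $K+i\delta_0$.

Since $\delta_0$ is arbitrary, the measures of $m_\pm$ and $m_\pm^\iota$ differ on $I_l$ by $o(1)\langle|l|-K\rangle^{-9/10}$ in variation. Another use of (4) gives $m_\pm=m_\pm^\iota+o(1)\delta^{-4/5}$. With (1), this proves (3).

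*Changing sides.* By symmetry, suppose that $\mu=\mu_N$ is a pole of $m_-$. For $z_0=\mu+i\tau$, $\tau>0$, put $a=s_-(z_0)$ and $B=(z-z_0)/(z-\bar z_0)$. Replace $Y_\pm$ by $\Phi Y_\pm$, where
$$\Phi=\begin{pmatrix}1&-a\\-\bar a&1\end{pmatrix}^{-1}\begin{pmatrix}1&0\\0&B\end{pmatrix}\begin{pmatrix}1&-a\\-\bar a&1\end{pmatrix}.$$
This is a Schur step on $s_-$ and an inverse Schur step on $s_+$. It preserves inner functions and the real set $\{s_+s_-=1\}$. Now repeat the operation at $-\bar z_0$.

The composite, multiplied by $(z-\bar z_0)(z+z_0)$, is a monic quadratic matrix polynomial. It annihilates the line of $Y_-$ at the four simple zeros $\pm z_0,\pm\bar z_0$ of its determinant. These conditions determine it, since the quotient of two solutions is entire and tends to $I$. It is therefore symmetric, and we obtain a state.

As $\tau\to0$,
$$\Phi\to I+\frac{i\,YY^*J}{|s_-'(\mu)|(z-\mu)},\qquad Y=(-1,1)^T .$$
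This matrix transfers the polar part $2/(|s_-'(\mu)|(\mu-z))$ from $m_-$ to $m_+$. The second operation does the same at $-\mu$.

We have $\tau|a|/(1-|a|^2)=o(1)\langle\tau\rangle^{1/5}$. For $\tau\ge\delta_0$ this follows from (3). For $\tau\le\delta_0$, the Schwarz–Pick lemma and (3) at $\mu+i\delta_0$ bound the left side by $C\delta_0$. Hence
$$\Phi=\operatorname{diag}(1,B)+o(1)|z-\bar z_0|^{-4/5}. \tag{5}$$
So (3) persists, with a larger $C$, where $|B|\ge1/2$. If the disc $|B|\le1/2$ meets $\operatorname{Im}z\ge y_*$, the bound on its boundary is $o(1)\tau^{-4/5}$. The maximum principle then gives (3) inside it. The second operation is treated in the same way.

The product of the two factors $B$ tends to $1$ locally uniformly as $|z_0|\to\infty$. So letting $\tau$ run from $\infty$ to $0$ changes the side continuously. By (5), these paths also converge to the state of $q_1$ as $N\to\infty$.

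Concatenate all the steps on $[1/3,2/3)$. Choose $K(t)=k_N+O(1)$ during step $N$, and let $D(t)\to\infty$ slowly enough. Then (3) implies (2). ∎

### Conventions along the path

From now on we usually omit $t$, and all estimates are uniform in $t$. The weight $d$ is 1-Lipschitz, $d\le1+\langle k\rangle$, and $\inf_td_t(k)\to\infty$ as $|k|\to\infty$. Summing the three terms in its definition separately gives
$$\sum_l\frac{d(l)^{-\alpha}}{\langle k-l\rangle}\le Cd(k)^{-\beta}\qquad(0<\beta<\alpha<1). \tag{6}$$
Put $d(z)=d(\operatorname{Re}z)$ and $\|F\|_\alpha=\sup d^\alpha|F|$. Sequences are regarded as functions on $\{k_n\}$.

Continuity in $t$ of a function of $z$ or $k$ means continuity at each fixed argument. Sums and integrals bounded as in (6) have uniformly small tails, so they preserve continuity. So do uniformly convergent Neumann series and Picard iterations.

By (2), compactness in $t$ and the maximum principle, $|M|\le C$ on $\operatorname{Im}z\ge1$. By (2) and normal families, $M(k+\cdot)\to\frac i2I$ as $|k|\to\infty$. Therefore
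$$\epsilon_j:=\sup_t\ \sup_{\substack{S\subset[j-2,j+2]\\ S\text{ an interval}}}\Big|\Sigma(S)-\frac{|S|}{2\pi}I\Big|\longrightarrow0 .$$

Call an even function $A\ge1$ *slow* if on $[0,\infty)$ it is smooth, nondecreasing and unbounded, and $A(k)/\log(2+k)$ is nonincreasing. Such functions can grow as slowly as we wish.

Taking $R=A(k)$ in (2), with $A$ slow enough, we obtain
$$|M-\tfrac i2I|\le Cd^{-70\sigma}\quad\text{on }\ \Gamma=\{k+i\gamma(k)\},\qquad \gamma=1+\frac{\log d}{A}. \tag{7}$$
The function $\gamma$ is uniformly Lipschitz. Next fix a slow function $L$ such that
$$L\gamma=o(\log d),\qquad L(j)\epsilon_j\to0,\qquad c(6L(k))=O(k^\sigma). \tag{8}$$
Here $c(u)$ is the norm of $\hat\Sigma$ on $1\le|x|\le u$, for $q_0$ or $q_1$, in $W^{1,p}$ or $C^{m+1}$. It is finite by Lemma 1 and (F1). For $\mathcal X=C^\infty$ we impose the last condition for every finite $m$, by a diagonal choice.

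## 4. Changing infinitely many norming constants

Identify $v\in\mathbb R^3$ with the matrix $\begin{pmatrix}v_0&v_1+iv_2\\ v_1-iv_2&v_0\end{pmatrix}$. Then
$$\Psi_n\Psi_n^*=w_n\mathbf n_n,\qquad \mathbf n=(1,\operatorname{Re}Z,\operatorname{Im}Z).$$
If an $\mathbb R^3$-valued measure $\nu$ has Cauchy transform $B=\begin{pmatrix}\beta_0&\beta_-\\ \beta_+&\beta_0\end{pmatrix}$, put
$$(\Lambda\nu)_\pm=\mp2i\,(g\beta_\pm-r_\pm\beta_0).$$
This is the variation of $r$ when $MJ$ varies by $-i[BJ,MJ]$.

**Lemma 3.** *Let a state have $|M|\le C$ on $\operatorname{Im}z\ge1$, and let $0<\beta<\alpha<1/2$. For every real even sequence $f$ with $\|f\|_\alpha$ small there is a state $s^f$ with the following properties on $\operatorname{Im}z\ge1$.*

*(a) $\|M^f-M\|_\beta\le C\|f\|_\alpha$.*

*(b) $r^f=r+\Lambda(f\Sigma)+\mathcal R(f)$, where $\mathcal R(0)=0$ and*
$$\|\mathcal R(f)-\mathcal R(\tilde f)\|_{2\beta}\le C(\|f\|_\alpha+\|\tilde f\|_\alpha)\|f-\tilde f\|_\alpha .$$

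*(c) $\partial_\tau M^{\tau f}J=-i[B^\tau J,M^{\tau f}J]$, where $B^\tau$ is the Cauchy transform of $f\Sigma^{\tau f}$.*

*The construction preserves continuity in $t$.*

*Proof.* This is the double commutation method, written in terms of Pick matrices. Take points $z_a\in\overline{\mathbb C_+}$ and vectors $Y_a\in\mathbb CY_-(z_a)$, with $Y_a=\Psi_n$ when $z_a=k_n$. The matrix
$$P_{ab}=\frac{Y_b^*JY_a}{i(z_a-\bar z_b)}$$
is nonnegative. Its diagonal entries at real points are defined as limits. Using $Y_+$ and the opposite sign gives $P^+\ge0$. On the points $k_n$ both matrices are real, and $P+P^+=I$ by the definition of $w_n$.

First let $f$ have finite support. Put $h=e^f-1$, extended by zero to all other points. Define
$$\tilde Y=(1+Ph)^{-1}Y,\qquad \tilde P=(1+Ph)^{-1}P .$$
Since $h>-1$ and $0\le P\le I$ on the support of $h$, the inverse exists and $\tilde P\ge0$. With $\mathsf Z=\operatorname{diag}(z_a)$ we have
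$$\mathsf Z\tilde P-\tilde P\mathsf Z^*=(1+Ph)^{-1}(\mathsf ZP-P\mathsf Z^*)(1+hP)^{-1}.$$
So $\tilde P$ is the Pick matrix of $\tilde Y$. Away from the $k_n$, we have $\tilde Y=\Phi Y$, where
$$\Phi(z)=I-i\sum_n\frac{h_nU_n\Psi_n^*J}{k_n-z},\qquad U=(1+Ph)^{-1}\Psi. \tag{9}$$
If $Y_-$ is normalized to equal $\Psi_n$ at $k_n$, then $\Phi Y_-$ is analytic there, with value $U_n$.

Apply the same construction to $Y_+$, $P^+$ and $-f$. On the points $k_n$,
$$1+P^+(e^{-f}-1)=(1+Ph)e^{-f}.$$
So we obtain the same $\Phi$, the value $e^{f_n}U_n$ at $k_n$, and
$$e^{f_n}\tilde P_{nn}+e^{-f_n}\tilde P^+_{nn}=1. \tag{10}$$
In particular $U_n\ne0$, since otherwise both terms would vanish.

The function $\det(\Phi Y_+,\Phi Y_-)$ is analytic and vanishes at each $k_n$. Hence $\det\Phi$ is entire, and equals 1. Thus $\Phi Y_\pm$ define a state with $M^fJ=\Phi MJ\Phi^{-1}$. It is symmetric because $f$ is even. By (10), $\Psi_n^f=e^{f_n/2}U_n$. Replacing $f$ by $\tau f$ and differentiating gives $\partial_\tau\tilde Y=-\tilde Pfe^{\tau f}\tilde Y$, which yields (c).

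For general $f$ use the norms $\sup_jd(j)^\beta\|v\|_{\ell^2(I_j)}$. The bound on $M$ gives $\|\Psi\|_{\ell^2(I_j)}\le C$. The formula for $P$, together with $0\le P\le I$, gives
$$\|1_{I_j}P1_{I_l}\|\le C\langle j-l\rangle^{-1}.$$
By (6), $Ph$ maps the unweighted space into the weighted one, with norm $O(\|f\|_\alpha)$. So (9) converges and is analytic in small complex $f$.

The identities above, including (10), pass to the limit from the truncations of $f$. By (6), $\|\Phi-I\|_\beta=O(\|f\|_\alpha)$, and the nonlinear part of $\Phi$ is $O(\|f\|_\alpha^2)$ in $\|\cdot\|_{2\beta}$. This gives (a), and Cauchy's estimates give (b). ∎

## 5. Rotating the phases

Let $a_j(t)$, $j\ge1$, be continuous unimodular functions on $(0,1)$. They will be chosen in Section 6, and no constant in this section depends on them. Put
$$u_j(z)=e^{3iL(j)z}\int_{I_j}\varphi_{L(j)}(z-k)\,dk,\qquad b^+(z)=\sum_{j\ge1}d(j)^{-2\sigma}\Big(a_ju_j(z)+\overline{a_ju_j(-\bar z)}\Big).$$
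Note that $\hat u_j$ is supported in $[L(j),5L(j)]$. Let $b$ and $\tilde b$ be the entire functions equal on $\mathbb R$ to $\operatorname{Re}b^+$ and $\operatorname{Im}b^+$. Then $b$ is even.

Slowness gives $L(j)\gamma(k)\le L(k)\gamma(k)+C\log(1+|j-k|)$. So (8) and the bound on $\varphi$ imply
$$|b^+|\le Cd^{-2\sigma}\ \text{ on }\mathbb R,\qquad |b^+|\le Cd^{-\sigma}\ \text{ for }|\operatorname{Im}z|\le2\gamma. \tag{11}$$
On the middle half $I_j'$ of $I_j$,
$$\tilde b(k)=d(j)^{-2\sigma}\big(\operatorname{Im}(a_je^{3iL(j)k})+o(1)\big)\qquad(j\to\infty). \tag{12}$$

Let $\theta=\theta_0t(1-t)$, with $\theta_0>0$ small and fixed. Define the *rotated state* $s^\circ=s^{\theta b}$ by Lemma 3. The superscript $\circ$ marks quantities belonging to it.

**Lemma 4.** *(a) On $\Gamma$, $|M^\circ-\frac i2I|\le Cd^{-70\sigma}$.*

*(b) We have $w_n^\circ\asymp w_n$ and $Z_n^\circ=Z_n\exp\big(i\theta\tilde b(k_n)+O(\theta d(k_n)^{-70\sigma})\big)$.*

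*(c) There is a symmetric pair $r^*$, bounded and analytic on $\operatorname{Im}z\ge1$ and continuous in $t$, with $\|r^\circ-r^*\|_{12\sigma}\le C\theta^2$ on $\Gamma$. The path $\rho[r^*]$ is continuous in $\mathcal Q$ on $[0,1]$. Also $r^*=r$ at $t=0,1$, and $r^*=0$ for $1/3\le t\le2/3$.*

*Proof.* Write $M^\tau=M^{\tau b}$ for $0\le\tau\le\theta$. In Lemma 3(c) we may replace $B^\tau$ by the entire function $G^\tau=B^\tau-bM^\tau$:
$$\partial_\tau M^\tau J=-i[G^\tau J,M^\tau J]. \tag{13}$$
For $z$ on or between $\Gamma$ and $\bar\Gamma$, Cauchy's formula gives
$$G^\tau(z)=-\tfrac12\tilde b(z)I+\frac1{2\pi i}\Big(\int_\Gamma-\int_{\bar\Gamma}\Big)\frac{b(w)-b(z)}{w-z}\big(M^\tau(w)\mp\tfrac i2I\big)\,dw, \tag{14}$$
with the upper sign on $\Gamma$. To check this, start with a finite partial sum of $b$, and write $G^\tau$ as the Cauchy integral of $bM^\tau$. The constants $\pm\frac i2I$ contribute $-\frac12\tilde bI$. The term containing $b(z)$ integrates to zero when the contours are closed outwards. Then pass to the limit using (11).

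By (11), the difference quotient in (14) is at most $C(d(w)^{-\sigma}+d(z)^{-\sigma})/\langle w-z\rangle$. Suppose $M^\tau-\frac i2I=O(d^{-\alpha})$ on $\Gamma$, with $0<\alpha\le70\sigma$. By (6), the integral in (14) and the right side of (13) are then $O(d^{-\alpha-\sigma/2})$. Lemma 3(a) gives the hypothesis for $\alpha=\sigma$. Integrating in $\tau$, using (7), and repeating finitely often, we reach $\alpha=70\sigma$. This proves (a).

It also gives $G^\tau(k_n)=-\frac12\tilde b(k_n)I+O(d^{-70\sigma})$. Taking residues in (13) proves (b).

For (c), the same estimates give $\|M^\tau-M\|_{70\sigma}\le C\tau$ on $\Gamma$. Substituting this in (13) and (14), we obtain
$$r^\circ=r+\theta\Lambda(b\Sigma)+O(\theta^2d^{-70\sigma})\quad\text{on }\Gamma. \tag{15}$$

Now let $t\le1/3$ or $t\ge2/3$. The unrotated state is then that of $q_0$ or $q_1$, and $d\asymp\langle k\rangle$. Put $T=\theta^{-9/5}$. Split $b=b_{lo}+b_{hi}$, where $b_{lo}$ has coefficients $a_j\hat\varphi(j/T)$.

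For the high part, the second bound in (11) improves to
$$Cd^{-\sigma}\min(1,d/T)\le CT^{-58\sigma}d^{57\sigma}.$$
So (14), (7) and (6) give, on $\Gamma$,
$$\|\Lambda(b_{hi}\Sigma)\|_{12\sigma}\le CT^{-58\sigma}\le C\theta. \tag{16}$$

The low part is a finite combination, with continuous coefficients, of fixed even real Schwartz functions $u$. For each of them, the entries of the Cauchy transform of $u\Sigma$ have transforms in $C^\infty[0,\infty)$. They satisfy $\beta_0(-z)=-\beta_0(z)$ and $\beta_-(z)=-\beta_+(-z)$. By Lemma 1, (F1) and (F2), $\rho[\Lambda(u\Sigma)]\in\mathcal Q$.

We claim that $\theta\rho[\Lambda(b_{lo}\Sigma)]\to0$ in $\mathcal Q$ as $\theta\to0$. Fix a seminorm on $[-\ell,\ell]$. The finitely many $j$ with $L(j)\le\ell+1$ contribute $O(\theta)$.

Let $u$ be the sum of the other terms. Then $\hat u$ is supported in $\ell+1\le|x|\le5L(2T)$, and Plancherel's theorem gives $\|\hat u\|_{L^1}\le C(TL(2T))^{1/2}$. Since $\widehat{u\Sigma}=\hat u*\hat\Sigma/2\pi$, the contribution of $u$ is at most
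$$C\theta\,(TL(2T))^{1/2}\,c(6L(2T))\le C\theta T^{52\sigma}\longrightarrow0 .$$
This proves the claim.

Finally put $r^*=\psi(t)\big(r+\theta\Lambda(b_{lo}\Sigma)\big)$, where $\psi$ is continuous, equals 1 near $t=0,1$, and vanishes on $[1/3,2/3]$. Where $\psi=1$, the required bound follows from (15) and (16). Elsewhere $\theta$ is bounded below, and both $r^\circ$ and $r^*$ are $O(d^{-12\sigma})$ on $\Gamma$. ∎

## 6. A suitable rotation removes the degeneracy

In this section a *function of type $R$* is an entire function of exponential type at most $R$ that maps $\mathbb R$ into $\mathbb R^3$. By Phragmén–Lindelöf, those bounded on $\mathbb R$ by $Ce^{5|k|^{1/2}}$ form a compact family for locally uniform convergence.

Write $[F]_S=\sum_{k_n\in S}w_n|F(k_n)|$ and $\mathbf n^\perp=(0,-\operatorname{Im}Z,\operatorname{Re}Z)$. For $X\in\mathbb R^3$ put $\omega_X=2X_0(X_1\operatorname{Re}Z+X_2\operatorname{Im}Z)$. Then
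$$|X\times\mathbf n|^2\ge|X|^2-\omega_X,\qquad (X\cdot\mathbf n)^2+(X\cdot\mathbf n^\perp)^2=|X|^2+\omega_X. \tag{17}$$
Let $S\subset[j-2,j+2]$ be a union of $O(L(j))$ intervals, and let $F$ be uniformly bounded and Lipschitz. By (8),
$$\sum_{k_n\in S}w_nF(k_n)\mathbf n_n=\frac1{2\pi}\Big(\int_SF,\ 0,\ 0\Big)+o(1)\qquad(|j|\to\infty). \tag{18}$$
In particular, the terms $\omega_X$ average to zero on such sets.

We first need a sampling inequality of Logvinenko–Sereda type.

**Lemma 5.** *If $X$ has type $R$ and $X(k)=O(e^{4|k|^{1/2}})$, then for every $j$*
$$\sup_k|X(k)|e^{-5|k-j|^{1/2}}\le C_R\sup_l\,[X\times\mathbf n]_{I_l}e^{-5|l-j|^{1/2}}.$$

*Proof.* Suppose this fails along a sequence of triples $(X,j,t)$. Let the left supremum be attained at $c$, and normalize $|X(c)|=1$. Then $|X(k)|\le e^{5|k-c|^{1/2}}$, and $[X\times\mathbf n]_{[c-u,c+u]}\to0$ for each $u$. Pass to a subsequence along which $t$ converges and $X(c+\cdot)$ has a nonzero limit.

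If $|c|\to\infty$, then (17) and (18) force the limit to vanish on $[0,1]$. This is a contradiction.

If $c$ stays bounded, we obtain a state on the path and a function $X\not\equiv0$ of type $R$ with $X(k_n)=X_0(k_n)\mathbf n_n$ for all $n$. Each component of $X$ that is not identically zero has $O(u)$ zeros in $[0,u]$. So there are intervals of a fixed length, arbitrarily far out, on which every component has constant sign. On each of them, all the $Z_n$ lie in one closed quadrant. This contradicts (18). ∎

**Lemma 6.** *One can choose the $a_j$, and a nondecreasing sequence $R(j)\to\infty$, so that the following holds for all large $j$ and all $0<t<1$. If $c\in\bar I_j$ and $Q$ has type $R(j)$, with*
$$|Q(c)|=1,\qquad |Q(k)|\le e^{2|k-c|^{1/2}}, \tag{19}$$
*then*
$$\sup_l\,[Q\cdot\mathbf n^\circ]_{I_l}e^{-2|l-c|^{1/2}}\ge\theta\,d(j)^{-3\sigma}. \tag{20}$$

*Proof.* Put $\eta=\theta d(j)^{-2\sigma}$ and $p_a(k)=\operatorname{Im}(ae^{3iL(j)k})$. Call $a\in S^1$ *$(R,\varepsilon)$-bad at $(j,t)$* if there are $c\in\bar I_j$ and $Q$ of type $R$ satisfying (19) and
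$$[Q\cdot\mathbf n]_{I_l}\le C_0\eta e^{3|l-j|^{1/2}}\ \text{ for all }l,\qquad [Q\cdot\mathbf n+\eta p_a\,Q\cdot\mathbf n^\perp]_{I_j'}\le\varepsilon\eta. \tag{21}$$
This definition involves only the unrotated state.

Fix $C_0$ large. By Lemma 4(b), (11) and (12), failure of (20) for a function of type $R$ makes $a_j$ $(R,\varepsilon_j')$-bad. Here $\varepsilon_j'\to0$ is independent of $R$, of $t$, and of all the coefficients $a_l$.

**Claim.** For each $R$ there is $\varepsilon>0$ such that, for all large $j$ and all $t$, the bad set has diameter less than 1.

Otherwise there are sequences $j\to\infty$, $\varepsilon\to0$ and $t$, and bad points $a^1,a^2$ with $|a^1-a^2|\ge1$. Let $Q^1,Q^2$ be corresponding functions, and put $X=Q^1\times Q^2/\eta$. Then
$$X\times\mathbf n=\eta^{-1}\big((Q^1\cdot\mathbf n)Q^2-(Q^2\cdot\mathbf n)Q^1\big).$$
The first condition in (21) and Lemma 5 give $|X(k)|\le Ce^{5|k-j|^{1/2}}$. After translating by $j$ and passing to a subsequence, $X,Q^1,Q^2$ have limits $X_\infty,Q^1_\infty,Q^2_\infty$. The last two are nonzero.

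We have $(Q^1\cdot\mathbf n^\perp)Q^2-(Q^2\cdot\mathbf n^\perp)Q^1=\eta X\times\mathbf n^\perp\to0$ on $I_j$. The second condition in (21) therefore gives
$$\big[X\times\mathbf n-(p_{a^2}-p_{a^1})(Q^1\cdot\mathbf n^\perp)Q^2\big]_{I_j'}\to0. \tag{22}$$
Here $p_{a^2}-p_{a^1}=|a^1-a^2|\sin(3L(j)k+\vartheta)$ for some $\vartheta$.

First restrict (22) to the part of $I_j'$ where the sine has modulus at most $\kappa$. Since $L(j)\to\infty$, these sets are asymptotically uniformly distributed, with positive density. All functions involved are bounded. So (17) and (18) give
$$\int_{1/4}^{3/4}|X_\infty|^2\le C\kappa .$$
As $\kappa>0$ is arbitrary, $X_\infty=0$.

Next restrict (22) to the part $S$ where the sine has modulus at least $1/2$. We get $[(Q^1\cdot\mathbf n^\perp)Q^2]_S\to0$. Also $[Q^1\cdot\mathbf n]_S\to0$ by (21). Now (17) and (18) give
$$\int_{1/4}^{3/4}|Q^1_\infty|^2|Q^2_\infty|^2=0.$$
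This is impossible for nonzero entire functions, and the claim follows.

Choose $R(j)\to\infty$ so slowly that the $(R(j),\varepsilon_j')$-bad sets have diameter less than 1 for all large $j$. For fixed $j$, the set of bad pairs $(t,a)$ is closed in $(0,1)\times S^1$, by compactness of the family (19). Replace each nonempty fibre by the shortest arc containing it. The set remains closed, and its complement has nonempty connected fibres.

That complement has a continuous section $a_j(t)$. Indeed, it has constant sections on a locally finite cover by intervals. On an overlap, two such values are joined by a compact arc in one fibre. By openness, this arc can be traversed in a short time. With this choice $a_j(t)$ is never bad, so (20) holds. For the finitely many remaining $j$ take $a_j=1$. ∎

## 7. Solving the linear problem

For a symmetric function $y$ on $\mathbb R$, write $\mathbf y=\begin{pmatrix}0&\bar y\\ y&0\end{pmatrix}dk$.

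**Lemma 7.** *There is $K_1$ with the following property. For $0<t<1$ and symmetric $y$ vanishing on $(-K_1,K_1)$, there are a real even sequence $f$ and a symmetric matrix density $e$, both real-linear in $y$, such that*
$$\|f\|_{7\sigma}\le C\theta^{-1}\|y\|_{10\sigma},\qquad \|e\|_{1/2}\le C\|y\|_{10\sigma},$$
*and $\nu=\mathbf y-f\Sigma^\circ-e\,dk$ satisfies $\rho[\Lambda^\circ\nu]\in C^\infty(\mathbb R)$.*

*If $y$ is continuous in $t$ and $\|y\|_{10\sigma}\le\theta^2$, then $f$ and $e$ are continuous in $t$. In that case $\rho[\Lambda^\circ\nu]$ is continuous in $C^\infty$ and tends to $0$ as $t\to0,1$.*

*Proof.* Fix a large $j$. Put $\omega(k)=e^{-|k-j|^{1/2}}$ and $R=R(\lfloor j/3\rfloor)$. We may assume $2\le R\le d(j)$. We show that bounded functions $Q$ of type $R$ satisfy
$$\sup_{\bar I_j}|Q|\le\frac{Cd(j)^{3\sigma}}\theta\sum_nw_n^\circ\,\omega(k_n)^2|Q(k_n)\cdot\mathbf n_n^\circ|+\frac C{d(j)}\int|Q|\omega. \tag{23}$$
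Let $|Q|\omega^2$ attain its maximum at $c$. The left side is at most $C|Q(c)|\omega(c)^2$.

If $|c-j|\le d(j)/2$, apply Lemma 6 to $Q/|Q(c)|$. This bounds the left side by the first term. Otherwise use $Q=Q*\varphi_{2R}$, which gives
$$\sup|Q|\omega\le CR\int|Q|\omega. \tag{24}$$
Since now $\omega(c)\le e^{-\sqrt{d(j)/2}}$, the second term suffices. This proves (23).

Let $\kappa\in\bar I_j$, and let $v$ be a coordinate vector of $\mathbb R^3$. By (23) and the Hahn–Banach theorem, there is a real sequence with
$$|f_n|\le C\theta^{-1}d(j)^{3\sigma}\omega(k_n)^2$$
such that $\varrho=v\delta_\kappa-f\Sigma^\circ$ satisfies
$$\Big|\int Q\cdot d\varrho\Big|\le Cd(j)^{-1}\int|Q|\omega \tag{25}$$
for all such $Q$.

The same $f$ works for nearby $(t,\kappa)$ if the constants are doubled. This follows from (24), its analogue for $Q'$, and dominated convergence. A partition of unity therefore makes $f$ continuous in $(t,\kappa)$.

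Put $e=\varrho*\varphi_{R/2}$. Testing (25) on translates of $\varphi_{R/2}$ gives $|e|\le Cd(j)^{-1}\omega$. The measure $\nu=\varrho-e\,dk$ has all moments, and $\hat\nu=0$ on $[-R/2,R/2]$. So its Cauchy transform
$$i\int_{R/2}^\infty e^{izx}\hat\nu(x)\,dx$$
is $O_{j,N}(\theta^{-1}|z|^{-N}e^{-R\operatorname{Im}z/2})$ on $\operatorname{Im}z\ge1$, for every $N$. The same holds for $\Lambda^\circ\nu$. Hence $\rho[\Lambda^\circ\nu]$ is smooth and vanishes on $(-R/2,R/2)$. It is continuous in $(t,\kappa)$, and its seminorms are $O_j(\theta^{-1})$.

Now integrate these solutions over $\kappa\ge K_1$ against the coordinates of $\mathbf y$. Add their images under $k\mapsto-k$ combined with complex conjugation, an operation that preserves $\Sigma^\circ$. The norm bounds follow because $d$ is Lipschitz. Since $R\to\infty$ with $j$, only finitely many $j$ contribute to $\rho[\Lambda^\circ\nu]$ on any compact set. This gives the remaining assertions. ∎

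## 8. Proof of the theorem

Let $\mathcal Cy$ denote $\Lambda\mathbf y$ computed with $g=1$ and $r=0$. For symmetric $y$, direct calculation gives
$$\rho[\mathcal Cy]=2\hat y,\qquad \Lambda^\circ\mathbf y=g^\circ\,\mathcal Cy .$$

Consider symmetric $y$ vanishing on $(-K_1,K_1)$, in the ball $\|y\|_{10\sigma}\le\varepsilon\theta^2$, where $\varepsilon>0$ is small and fixed. Take $f,e,\nu$ from Lemma 7. Then $\|f\|_{7\sigma}\le C\varepsilon\theta$. Apply Lemma 3 to $s^\circ$ and $f$, with $\alpha=7\sigma$ and $\beta=6\sigma$. The resulting state has
$$r^{new}=r^*+\mathcal Cy+E(y)-\Lambda^\circ\nu, \tag{26}$$
where
$$E(y)=(r^\circ-r^*)+(g^\circ-1)\mathcal Cy-\Lambda^\circ e+\mathcal R(f).$$
The pair $E(y)$ is symmetric, bounded and analytic on $\operatorname{Im}z\ge1$. By (6) and Lemmas 3, 4 and 7, on $\Gamma$ we have
$$\|E(0)\|_{12\sigma}\le C\theta^2,\qquad \|E(y)-E(\tilde y)\|_{12\sigma}\le C\|y-\tilde y\|_{10\sigma}. \tag{27}$$
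In the second bound, the factor $\theta^{-1}$ from Lemma 7 is cancelled by the factor $\|f\|_{7\sigma}=O(\theta)$ in Lemma 3(b).

So the remainder decays faster than the unknown, as in [CK]. We convert it into a function on $\mathbb R$, up to a smooth error. For $z\in\Gamma$ write $\lambda=L(\operatorname{Re}z)$, and put
$$\mathcal N_0E(k)=\frac1{4\pi}\int_\Gamma\big(E_+(z)\varphi_\lambda(k-z)-E_-(z)\varphi_\lambda(k+z)\big)\,dz .$$
This operator preserves symmetry. By (8), $\lambda e^{2\lambda\gamma}\le Cd^\sigma$, so $\|\mathcal N_0E\|_{11\sigma}\le C\|E\|_{12\sigma}$. Shifting the contour in $\rho[E]$ to $\Gamma$ gives, in the sense of distributions,
$$\rho[E](x)-2\widehat{\mathcal N_0E}(x)=\frac1{2\pi}\int_\Gamma\big(1-\hat\varphi(x/\lambda)\big)\big(E_+e^{-izx}-E_-e^{izx}\big)\,dz .$$
For bounded $x$, only a bounded part of $\Gamma$ contributes. So this difference is smooth.

Let $\mathcal N=1_{\{|k|\ge K_0\}}\mathcal N_0$ with $K_0\ge K_1$. Then $\rho[E]-2\widehat{\mathcal NE}$ is still smooth, and
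$$\|\mathcal NE\|_{10\sigma}\le C\sup_{|k|\ge K_0}d(k)^{-\sigma}\,\|E\|_{12\sigma}.$$
The coefficient tends to zero as $K_0\to\infty$, uniformly in $t$. By (27), for large $K_0$ the map $y\mapsto-\mathcal NE(y)$ is a uniform contraction of our ball. Its fixed point is continuous in $t\in(0,1)$. At $t=0,1$ put $y=0$ and $f=0$.

At the fixed point, (26) becomes
$$\rho[r^{new}]=\rho[r^*]+\big(\rho[E]-2\widehat{\mathcal NE}\big)-\rho[\Lambda^\circ\nu].$$
The last two terms are continuous paths in $C^\infty(\mathbb R)$ that vanish at $t=0,1$. This follows from the formula for $\rho[E]-2\widehat{\mathcal N_0E}$, from (27), and from Lemma 7. By Lemma 4(c), $\rho[r^{new}]$ is therefore a continuous path in $\mathcal Q$. It joins the data of $q_0$ to those of $q_1$, and it is smooth for $1/3\le t\le2/3$.

The functions $r^{new}_\pm$ are bounded on $\operatorname{Im}z\ge1$ and tend to zero along its boundary. So they tend to zero at $i\infty$. Lemma 1 now gives a continuous path $q_t\in\mathcal Q$ from $q_0$ to $q_1$ whose Weyl functions are the new states. For $1/3\le t\le2/3$, Lemma 1 with $\mathcal X=C^\infty$ shows that $q_t$ is smooth.

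The value $s_\pm(0)\in\{1,-1\}$ is continuous in $t$, so it equals 1 throughout. Hence $V_t=q_t^2+q_t'$ is a continuous path in $\mathcal X$ from $V_0$ to $V_1$, and $\operatorname{spec}H_{V_t}=\{k_n^2\}$ for every $t$. Undoing the translation and the energy shift completes the proof. ∎
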